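\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\Pc{\mathcal P}
\def\Qc{\mathcal Q}
\def\Tc{\mathcal T}
\def\Lc{\mathcal L}
\def\dd{\mathsf d}
\def\dil{\mathrm{dil}}
\def\ii{\mathrm i}
\def\eps{\varepsilon}
\def\vt{\vartheta}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}

\title[Exponential mixing: the H\"older hypoelliptic case]{Exponential Mixing for Stochastic PDEs:\\ The H\"older Hypoelliptic Case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract}:
We prove a criterion for uniqueness in law and exponential mixing of dissipative SPDEs driven by a noise $G\sigma(u)dW$. Here $G$ is a smoothing operator, and $\sigma\sigma^*$ is uniformly elliptic and H\"older continuous with an arbitrary exponent. The range of $G$ is only subject to a bracket condition. For the periodic 2D Navier--Stokes (NS) equations and the cubic Complex Ginzburg--Landau (CGL) equation on an interval, four modes are enough at every viscosity.

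\noindent The H\"older condition is optimal. For every modulus of continuity weaker than all powers, we construct a noise of the above form, acting on all modes, for which NS has two stationary solutions with different laws.

\section*{Introduction}

Consider a dissipative equation
$$
du+(\nu Au+B(u))\,dt=\phi(u)\,dW.
$$
Odasso \cite{Od} gave a general criterion for exponential mixing and applied it to NS under two assumptions. First, $\phi$ is bounded and Lipschitz for the Hilbert--Schmidt norm. Second, the range of $\phi(u)$ contains the first $N$ modes, uniformly in $u$, where $N$ is large in terms of the viscosity and of the size and Lipschitz constant of $\phi$. He treated CGL with a locally Lipschitz noise in the same way, and he raised the problem of a four-dimensional noise depending on the solution.

For noises which do not depend on the solution, the second assumption has been greatly weakened. Hairer and Mattingly \cite{HM1,HM2,HM3} proved exponential mixing under a bracket condition, which four modes satisfy for NS on the torus. Recent works reach localized noises \cite{LXZ,Zh} and equations without smoothing \cite{LL}. These methods linearize the equation, so they need differentiable coefficients. For NS with a non additive noise, the later results \cite{DP,FZ} keep a Lipschitz coefficient and a large number of forced modes.

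The first assumption has been weakened for other equations, when the noise is non degenerate. Kulik and Scheutzow \cite{KSch} obtained uniqueness in law and ergodic rates for delay equations with H\"older exponent larger than $1/2$. Han \cite{Han1} did so for heat equations with space-time white noise and exponent larger than $3/4$; see \cite{Han2} for uniqueness in law with smaller exponents. In finite dimension, a continuous elliptic covariance is enough for uniqueness in law \cite{SV}.

We weaken both assumptions together, for noises $\phi(u)=G\sigma(u)$. The operator $G$ takes values in smooth functions and has finite or infinite rank, and $a=\sigma\sigma^*$ is bounded above and below. For NS on the torus, at any viscosity, the results are the following.
\begin{enumerate}
\item If $a$ is H\"older continuous, with any exponent $\alpha>0$, and the range of $G$ contains four given modes, then solutions are unique in law and exponentially mixing (Theorem \ref{ThNS}).
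\item This is false for every modulus of continuity weaker than all powers. Stationary solutions need not be unique, even if all modes are forced (Theorem \ref{ThSharp}).
\end{enumerate}
In the counterexample, $\phi$ is H\"older continuous of every exponent less than $1$ for the Hilbert--Schmidt norm. Hence, on the torus, one cannot simply replace ``Lipschitz'' by ``H\"older'' in the assumptions of \cite{Od}. This is why we measure the continuity of the covariance relative to $G$.

Our theorems do not contain those of \cite{Od}. The range of $\phi(u)$ is here independent of $u$, and we need $B$ to preserve $\bigcap_s D(A^s)$, which excludes NS with no-slip boundary conditions.

The proof does not use the Girsanov transform and never differentiates $\sigma$. On a time interval of length $\tau$, a solution is determined, up to an arbitrary power of $\tau$, by finitely many iterated integrals of its noise. We couple these integrals and not the noises themselves. A small H\"older exponent is compensated by a high order of expansion. Moreover, multiplying the iterated integrals by the exponential of a Lie polynomial has the same effect as translating the initial condition along the corresponding bracket. So the difference of the low modes can be erased at each step, even if these modes are not forced, and a Foias--Prodi estimate gives a contraction.

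Several ingredients are borrowed. Stochastic Taylor expansions and nilpotent models go back to \cite{RS,BA}. Iterated integrals are matched or coupled for numerical purposes in \cite{LV,Da}. Our integration by parts is that of Kusuoka and Stroock \cite{KuS}; we need constants which are polynomial in the dimension. Freezing the covariance is the usual approach to martingale problems \cite{SV,BP,Me}. The use of an auxiliary process follows \cite{Od}, and the deduction of uniqueness in law and mixing from a single coupling follows \cite{KSch}. The last step is the weak Harris argument of \cite{HMS}, with a weighted distance as in \cite{BKS}.

Section 1 contains the finite-dimensional estimates. The criterion (Theorem \ref{ThCrt}) is stated and proved in Section 2. It is applied to NS in Section 3, where the counterexample is also built, and to CGL in Section 4.

\section{Preliminaries}

\subsection{Admissible martingales}

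Fix $\Lambda\ge1$, and let $E$ be the Hilbert space of sequences with $\sum_{i\geq1} i^{-2}x_i^2<\infty$. A continuous process $X$ in $E$ or in $\R^d$, with $X(0)=0$, is called \emph{admissible} if its coordinates are martingales and
$$
d\langle X^i,X^k\rangle_t=a_t^{ik}dt,\qquad 0\le a_t\le\Lambda \ \text{ as an operator on $\ell^2$ or $\R^d$}.
$$
We call $a_t$ the covariance of $X$, and we set $X^0(t)=t$.

Let $Y$ be a continuous semimartingale in a Hilbert space, with martingale part $\sum_{k\ge1}\int Y^kdX^k$. For $p\ge2$, put
$$
\mathcal N_p(Y)=\sup_{t\le1}\Big(\norm{Y_t}_{L^p(\Omega)}+\Big\Vert\Big(\sum_k|Y^k_t|^2\Big)^{1/2}\Big\Vert_{L^p(\Omega)}\Big).
$$
For $i\geq1$ we have $Y\circ dX^i=YdX^i+\frac12\sum_kY^ka^{ki}_tdt$. So the Burkholder inequality gives
\begin{equation}\label{Strat}
\mathcal N_p\Big(\int_0^\cdot Y\circ dX^i\Big)\le C_{p,\Lambda}\,\mathcal N_p(Y),\qquad i\ge0.
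\end{equation}

\subsection{Couplings}\label{SecCoup}

We write $\norm\cdot_*$ for the norm dual to the bounded Lipschitz norm. For a continuous cost $c\geq 0$, $W_c(\lambda,\lambda')$ is the infimum of $\E\, c(Y,Y')$ over the couplings $(Y,Y')$ of $(\lambda,\lambda')$. It is convex with respect to mixtures \cite[Theorem 4.8]{Vi}.

Two facts about laws on Polish spaces will be used. First, a coupling of measurable images of $\lambda$ and $\lambda'$ lifts, by disintegration, to a coupling of $(\lambda,\lambda')$. Second, fix a Borel subset $F$ of the product space and $\eps>0$. On the set of pairs of laws which admit a coupling $\pi$ with $\pi(F)\ge1-\eps$, such a coupling can be chosen in a universally measurable way. This is the Jankov--von Neumann theorem \cite[Theorem 18.1]{Ke}, and it allows us to build couplings step by step in time.

\subsection{Signatures}

Fix integers $m,d\ge1$ and $\beta\in(0,1)$. \emph{The letter $D$ denotes a quantity of the form $Cd^{C}$, with $C$ independent of $d$.} The constant $C$ may depend on $m,\beta,\Lambda$ and on the order of the moments considered, and it may change from line to line.

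The weight $[w]$ of a word $w=i_1\dots i_k$ is its length, with the letter $0$ counted twice. Let $\Tc$ be the free real algebra on $z_0,\dots,z_d$, modulo the monomials of weight larger than $m$. Its elements are written $g=\sum_{[w]\le m}g^wz_w$, where $z_w=z_{i_1}\cdots z_{i_k}$. The norm $|g|=\sum|g^w|$ is submultiplicative, and $\dim\Tc\le D$. The affine space $\Tc_1=\{g^\emptyset=1\}$ is a group. We denote by $\dil_r$ the automorphism $z_w\mapsto r^{[w]}z_w$, and we set
$$
Z_{w,i}=[z_{i_1},[z_{i_2},\dots,[z_{i_k},z_i]\dots]],\qquad 1\le i\le d.
$$
For a function $f$ on $\Tc_1$, $\norm f_{(\beta)}$ is the sum of its supremum norm and its $\beta$-H\"older seminorm.

The \emph{signature} of an admissible martingale $X$ is the solution in $\Tc_1$ of
$$
dS=\sum_{i=0}^dSz_i\circ dX^i,\qquad S_0=1.
$$
Its coefficients $S^w_t$ are the iterated Stratonovich integrals of $X$. By \eqref{Strat}, the Doob inequality and the identity $S^{-1}=\sum_{k\le m}(1-S)^k$, each moment of $\sup_{t\le1}(|S_t|+|S_t^{-1}|)$ is at most $D$.

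Let $\bar a$ be a symmetric $d\times d$ matrix with $\Lambda^{-1}\le\bar a\le\Lambda$. We denote by $\bar S$ the signature of $\bar a^{1/2}W$, where $W$ is a standard Brownian motion in $\R^d$.

\begin{Lemma}\label{LemGram}
The matrix $\Gamma=\big(\int_0^1\bar S^w_t\bar S^{w'}_tdt\big)_{[w],[w']\le m}$ is almost surely invertible, and each moment of $\norm{\Gamma^{-1}}$ is at most $D$.
\end{Lemma}

\begin{proof}
For a linear form $\lambda$ on $\Tc$ with dual norm $1$, put $\Gamma(\lambda)=\int_0^1\lambda(\bar S_t)^2dt$. We first show that $\E\Gamma(\lambda)\ge1/D$.

Let $I$ be the signature of $W$ defined with It\^o integrals. Then $\bar S$ is the image of $I$ by the automorphism
$$
z_0\mapsto z_0+\tfrac12\sum_{i,k}\bar a^{ik}z_iz_k,\qquad z_i\mapsto\sum_k(\bar a^{1/2})^{ik}z_k .
$$
This map and its inverse have norm at most $D$, so we may argue on $I$. If $w=0^{k_0}i_10^{k_1}\dots i_n0^{k_n}$ with $i_l\ge1$, then
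$$
I_t^w=\int_{0<t_1<\dots<t_n<t}\ \prod_{l=0}^n\frac{(t_{l+1}-t_l)^{k_l}}{k_l!}\,dW^{i_1}_{t_1}\cdots dW^{i_n}_{t_n},\qquad t_0=0,\ t_{n+1}=t.
$$
Different sequences $(i_1,\dots,i_n)$ give orthogonal variables. For a fixed sequence, the Gram matrix in $L^2(dt\otimes\P)$ is that of distinct monomials on a simplex. It is positive definite and depends only on $n$ and $m$. This proves the claim.

Since $\E\Gamma(\lambda)^2\le D$, the Paley--Zygmund inequality gives a quantity $D_1\ge\dim\Tc$ of type $D$ such that $\P(\Gamma(\lambda)\ge1/D_1)\ge1/D_1$ for all $\lambda$ of norm $1$.

Let $K\ge D_1$ be an integer and $\Omega_K=\{\sup_{t\le1}(|\bar S_t|+|\bar S_t^{-1}|)\le K\}$. For $0\le l<K$ and $t\leq 1$ we have
$$
\bar S_{(l+t)/K}=\bar S_{l/K}\,\dil_{K^{-1/2}}\bar S^{(l)}_t,
$$
where $\bar S^{(l)}$ is a copy of $\bar S$ independent of the past. The form $g\mapsto\lambda(\bar S_{l/K}\dil_{K^{-1/2}}g)$ has norm at least $K^{-m/2}/|\bar S_{l/K}^{-1}|$. Conditioning successively on the $K$ intervals, we obtain
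$$
\P\big(\Omega_K\cap\{\Gamma(\lambda)<K^{-m-4}\}\big)\le e^{-K/D_1}.
$$
On $\Omega_K$, the map $\lambda\mapsto\Gamma(\lambda)$ is $2K^2$-Lipschitz on the unit sphere. A net of mesh $K^{-m-6}/4$ therefore gives
$$
\P\Big(\inf_\lambda\Gamma(\lambda)<\tfrac12K^{-m-4}\Big)\le\P(\Omega_K^c)+(12K^{m+6})^{D_1}e^{-K/D_1}.
$$
For any fixed $p$, the right-hand side is at most $K^{-p}$ as soon as $K\ge D$. The lemma follows.
\end{proof}

We set $\Qc_tf(g)=\E f(g\bar S_t)$ and $L_if(g)=\partial_\eps f(ge^{\eps z_i})|_{\eps=0}$. For $1\le j\le m$, we say that $Z\in\Tc$ has \emph{depth $j$ and size $\zeta$} if
$$
Z=\sum_{[w]<j}\ \sum_{i=1}^dc_{w,i}Z_{w,i}\quad\text{ with }\quad\sum|c_{w,i}|\le\zeta .
$$

\begin{Lemma}\label{LemKer}
Let $f$ be smooth on $\Tc_1$, with bounded derivatives and $\norm f_{(\beta)}\le1$. For $t\in(0,1]$ and $1\le i,k\le d$, the function $K_t^{ik}=L_iL_k\Qc_tf$ satisfies
\begin{equation}\label{Ker1}
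\Vert K_t^{ik}\Vert_{(\beta)}\le Dt^{-1},\qquad |K_t^{ik}(g)|\le Dt^{-1+\beta/2}|g|^\beta .
\end{equation}
If $Z$ has depth $j$ and size $\zeta$, then
\begin{equation}\label{Ker2}
|\Qc_tf(e^Z)-\Qc_tf(1)|\le D\zeta^{1/j}t^{-1/2}.
\end{equation}
\end{Lemma}

\begin{proof}
We use the standard rules of Malliavin calculus \cite[Chapter 1]{Nu}. Let $(\eps_i)$ be the canonical basis of $\R^d$. By variation of constants, the derivative of $\bar S_1$ in the direction $k(\cdot)\,\bar a^{-1/2}\eps_i\in L^2(0,1;\R^d)$ is
$$
\Big(\int_0^1\bar S_tz_i\bar S_t^{-1}k(t)\,dt\Big)\bar S_1 .
$$
Iterating $d(\bar SY\bar S^{-1})=\sum_l\bar S[z_l,Y]\bar S^{-1}\circ dX^l$, where $X=\bar a^{1/2}W$, we find
$$
\bar S_tz_i\bar S_t^{-1}=\sum_w\bar S^w_tZ_{w,i}.
$$
Hence the derivative of $\bar S_1$ in the random direction
$$
v_{w,i}(t)=\sum_{w'}(\Gamma^{-1})_{ww'}\bar S^{w'}_t\,\bar a^{-1/2}\eps_i
$$
is $Z_{w,i}\bar S_1$.

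The variables $\bar S^w_t$ lie in the first $m$ Wiener chaoses. So, by Lemma \ref{LemGram} and the formula for the derivative of an inverse, each Malliavin--Sobolev norm of $v_{w,i}$ is at most $D$. Let $J_{w,i}$ be the Skorokhod integral of $v_{w,i}$, and let $J^{ik}$ be that of $J_{\emptyset,k}v_{\emptyset,i}$. These variables are centred. Their $L^2$ norms are at most $D$, because the constants in the Meyer inequalities do not depend on the dimension. Put $R_ZF(g)=\partial_\eps F(e^{\eps Z}g)|_{\eps=0}$. For smooth $F$ with bounded derivatives, duality gives
$$
\E R_{Z_{w,i}}F(\bar S_1)=\E\big(F(\bar S_1)J_{w,i}\big),\qquad
\E R_{z_k}R_{z_i}F(\bar S_1)=\E\big(F(\bar S_1)J^{ik}\big).
$$

Since $\bar S_t$ has the law of $\dil_{\sqrt t}\bar S_1$, the second identity yields
$$
K_t^{ik}(g)=t^{-1}\E\big(f(g\,\dil_{\sqrt t}\bar S_1)J^{ik}\big).
$$
The first bound in \eqref{Ker1} follows from submultiplicativity. For the second, subtract $f(g)$ and use $|\dil_{\sqrt t}\bar S_1-1|\le\sqrt t\,|\bar S_1|$.

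In the same way, the first identity gives $|\partial_\eps\Qc_tf(e^{\eps Z})|\le D\zeta t^{-j/2}$. So the left-hand side of \eqref{Ker2} is at most $\min(2,D\zeta t^{-j/2})\le2(D\zeta t^{-j/2})^{1/j}$.
\end{proof}

\subsection{Coupling of two signatures}

\begin{Proposition}\label{PropSig}
There is a quantity $D_0$ of type $D$ with the following property. Let $\eta\in(0,\frac12]$, and let $Z$ have depth $j$ and size $\eta^j$. Let $b$ map $\Tc_1$ to the symmetric $d\times d$ matrices, with $D_0\norm b_{(\beta)}\log\frac1\eta\le1$. Let $X,X'$ be admissible in $\R^d$, with covariances $a_t,a'_t$ and signatures $S,S'$. Assume that
\begin{equation}\label{HypSig}
\E\norm{a_t-\bar a-b(e^ZS_t)}+\E\norm{a'_t-\bar a-b(S'_t)}\le\eta,\qquad t\le1.
\end{equation}
Then $X$ and $X'$ can be coupled so that
$$
\E\big(1\wedge|e^ZS_1-S'_1|^\beta\big)\le D\eta\log\tfrac1\eta .
$$
\end{Proposition}

\begin{proof}
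Let
$$
n(t)=\sup\big\{|\E f(e^ZS_t)-\E f(S'_t)|:\ \norm f_{(\beta)}\le1\big\}\le2 .
$$
By mollification, it is enough to consider smooth $f$ with bounded derivatives. The process $e^ZS$ solves the same equation as $S$. The It\^o formula for $r\mapsto\Qc_{t-r}f(e^ZS_r)$ gives
$$
\E f(e^ZS_t)=\Qc_tf(e^Z)+\frac12\int_0^t\E\sum_{i,k}(a_r-\bar a)^{ik}K_{t-r}^{ik}(e^ZS_r)\,dr .
$$
We subtract the same formula for $S'$. By \eqref{Ker2}, the first terms differ by at most $D\eta t^{-1/2}$.

Put $\eta'=\eta^{2/\beta}$. By the second bound in \eqref{Ker1}, the times with $t-r\le\eta'$ contribute at most $D\eta$. For the other times, we replace $a_r-\bar a$ by $b(e^ZS_r)$ and $a'_r-\bar a$ by $b(S'_r)$. By \eqref{HypSig} and the first bound in \eqref{Ker1}, this costs at most $D\eta\log\frac1\eta$. What remains is the difference of the expectations of one function, $\sum b^{ik}K^{ik}_{t-r}$, whose H\"older norm is at most $D\norm b_{(\beta)}/(t-r)$. Thus
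$$
n(t)\le D\eta\big(t^{-1/2}+\log\tfrac1\eta\big)+D\norm b_{(\beta)}\int_0^{(t-\eta')^+}\frac{n(r)}{t-r}\,dr .
$$
The finite number $n^*=\sup_{t\le1}t^{1/2}n(t)$ therefore satisfies
$$
n^*\le D\eta\log\tfrac1\eta+D\norm b_{(\beta)}\log\tfrac1\eta\ n^*.
$$
For a suitable $D_0$, the last term is at most $n^*/2$. We conclude by Kantorovich duality for the distance $1\wedge|\cdot|^\beta$.
\end{proof}

\section{A general criterion}

\subsection{Statement of the criterion}

Let $(H,|\cdot|)$ be a real Hilbert space. Let $A$ be self-adjoint on $H$, with an orthonormal eigenbasis $(e_n)$ and eigenvalues $1\le\mu_1\le\mu_2\le\dots\to\infty$. We denote by $P_N$ the projection on $e_1,\dots,e_N$, and we set $H^s=D(A^{s/2})$, $H^\infty=\bigcap_sH^s$ and
$$
\norm u_s=|A^{s/2}u|,\qquad\norm u=\norm u_1,\qquad\norm u_{s,\vt}=|(1+\vt A)^{s/2}u|\quad(\vt\ge0).
$$
The last norm is equivalent to $|u|+\vt^{s/2}\norm u_s$, uniformly in $\vt$. It measures the regularity at time $\vt$ of a solution which starts in $H$.

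We consider the equation
\begin{equation}\label{Eq}
du+(\nu Au+B(u))\,dt=G\sigma(u)\,dW,\qquad u(0)=x\in H.
\end{equation}
Here $\nu>0$, $W$ is a cylindrical Wiener process on $\ell^2$, $\sigma$ is a measurable map from $H$ to the bounded operators on $\ell^2$, and $G(x_i)_{i\geq1}=\sum_ix_ig_i$. The assumptions on the noise are the following.

\medskip
\noindent{\bf H0} {\it The vectors $g_i$ belong to $H^\infty$, and $\sum_ii^p\norm{g_i}_s<\infty$ for all $p$ and $s$.}

\medskip
\noindent{\bf H1} {\it There are $\Lambda\ge1$ and $\alpha\in(0,1]$ such that $a=\sigma\sigma^*$ satisfies, for all $u,v\in H$,}
$$
\Lambda^{-1}\le a(u)\le\Lambda,\qquad\norm{a(u)-a(v)}_{\Lc(\ell^2)}\le\Lambda|u-v|^\alpha .
$$

\begin{Remark}
A finite-dimensional noise corresponds to $g_i=0$ for large $i$. When $\mu_n$ grows like a power of $n$, as in our examples, {\bf H0} only expresses smoothness in space. Indeed, let $G$ be bounded from $\ell^2$ to every $H^s$. Discard its kernel, and orthonormalize any finite list of vectors followed by $G^*e_1,G^*e_2,\dots$ In the resulting basis, $g_i$ is orthogonal to $e_1,\dots,e_{i-i_0}$ for some $i_0$, and {\bf H0} follows.
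\end{Remark}

The other assumptions are deterministic and do not involve $\sigma$.

\medskip
\noindent{\bf A0} {\it For $x\in H$ and $X\in C([0,\infty);E)$ with $X(0)=0$, the equation
$$
\partial_t(u-GX)+\nu Au+B(u)=0,\qquad u(0)=x,
$$
has a unique solution $u=\Psi(x,X)$ in $C([0,\infty);H)\cap L^2_{\rm loc}([0,\infty);H^1)\cap C((0,\infty);H^\infty)$. If $x\in H^\infty$, it belongs to $C([0,\infty);H^\infty)$. The map $\Psi$ is non anticipative and continuous with values in $C([0,\infty);H)$.}

\medskip
\noindent{\bf A1} {\it $B(u)=\sum_{k=1}^nB_k(u,\dots,u)$, where $B_k$ is $k$-linear on $H^\infty$ and, for $s\in\N$ and $\vt\in(0,1]$,}
$$
\vt\norm{B_k(u_1,\dots,u_k)}_{s,\vt}\le C_s\prod_l\norm{u_l}_{s+2,\vt}.
$$

\noindent{\bf A2} {\it There is $c_0>0$ such that, for $u,r\in H^\infty$ and $N\geq1$, we have $(B(u),u)\ge0$ and}
\begin{align*}
-(B(u+r)-B(u),r)&\le\tfrac\nu2\norm r^2+c_0\norm u^2|r|^2,\\
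|P_N(B(u+r)-B(u))|&\le C_N(1+\norm u_2+\norm{u+r}_2)^n|r|.
\end{align*}

\noindent{\bf A3} {\it For every integer $s\ge1$ and $u\in H^\infty$,}
$$
-(B(u),A^su)\le\tfrac\nu2\norm u_{s+1}^2+C_s(1+|u|)^{C_s}+C_s1_{s\ge2}\norm u^{2s+2}.
$$

\noindent{\bf A4} {\it Consider the vector fields $F_0(u)=-\nu Au-B(u)$ and $F_i(u)=g_i$ on $H^\infty$. Let $\Lc$ be the linear span of the brackets $[F_{i_1},[\dots,[F_{i_k},F_i]\dots]]$ with $k\ge0$, $i_l\ge0$ and $i\ge1$. Then $\Lc$ contains every constant vector field $e_l$, $l\geq1$.}

\medskip
A \emph{solution} of \eqref{Eq} is a process $u=\Psi(x,X)$, where $X$ is admissible with covariance $a(u(t))$. This is the martingale formulation of \eqref{Eq}, with $X=\int\sigma(u)dW$.

\begin{Theorem}\label{ThCrt}
Assume {\bf H0}, {\bf H1} and {\bf A0}--{\bf A4}. For each $x\in H$, equation \eqref{Eq} has a solution, which is unique in law. The solutions form a Markov family with a Feller semigroup $(\Pc_t)$. This semigroup has a unique invariant probability measure $\mu$, and $\int|u|^2d\mu<\infty$. There are $C,\gamma>0$ such that, for every probability measure $\lambda$ on $H$ and $t\geq0$,
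\begin{equation}\label{Mix}
\norm{\Pc_t^*\lambda-\mu}_*\le Ce^{-\gamma t}\Big(1+\int_H|u|^2d\lambda(u)\Big).
\end{equation}
\end{Theorem}

Existence is standard, also for a random initial condition. Freeze the coefficient $\sigma(u)$ on each interval of a time grid. The resulting martingales are admissible, hence tight in $C([0,\infty);E)$. Since $a$ and $\Psi$ are continuous, every limit point as the mesh tends to $0$ gives a solution.

We shall also use that solutions are stable under conditioning. For fixed $t$, the conditional law of $X(t+\cdot)-X(t)$ given $X|_{[0,t]}$ almost surely defines a solution starting from $u(t)$. Indeed, the problem is defined by countably many martingales, and these remain martingales under regular conditional probabilities \cite[Theorem 1.2.10]{SV}.

The main step of the proof is Proposition \ref{PropStep}. It couples two arbitrary solutions on a time interval of length at most $\tau$, with a probability of failure at most $\tau^2$. It can therefore be iterated up to times of order one.

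\subsection{Energy estimates}

Put $B_0=\Lambda\sum_i|g_i|^2$ and $\gamma_0=\nu/(2B_0)$. If $u=\Psi(x,X)$ and $r=\Psi(y,X)-u$, then {\bf A2} gives
\begin{equation}\label{Diff}
\frac d{dt}|r|^2+\nu\norm r^2\le2c_0\norm u^2|r|^2,\qquad|r(t)|\le|x-y|\,e^{c_0\int_0^t\norm u^2}.
\end{equation}

\begin{Lemma}\label{LemEn}
Let $X$ be admissible and $u=\Psi(x,X)$. For $0<\gamma\le\gamma_0$,
\begin{align}
\E|u(t)|^2&\le e^{-2\nu t}|x|^2+B_0/(2\nu),\label{En1}\\
\E\exp\Big(\gamma|u(t)|^2+\gamma\nu\int_0^t\norm u^2\Big)&\le\exp(\gamma|x|^2+\gamma B_0t).\label{En2}
\end{align}
Let $\vt\in[0,1]$, and assume $x\in H^\infty$ if $\vt>0$. For $s\in\N$, $p\geq1$ and $T>0$, there is $C$, independent of $\vt$, $x$ and $X$, such that
\begin{equation}\label{En3}
\E\sup_{t\le T}\norm{u(t)}_{s,\vt+t}^p\le C(1+\norm x_{s,\vt})^C.
\end{equation}
\end{Lemma}

\begin{proof}
The It\^o formula gives $d|u|^2+2\nu\norm u^2dt\le B_0dt+dM$, where $M$ is a local martingale with $d\langle M\rangle\le4B_0\norm u^2dt$. This yields \eqref{En1} and
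\begin{equation}\label{En4}
|u(t)|^2+\nu\int_0^t\norm u^2\le|x|^2+B_0t+M_t-\frac\gamma2\langle M\rangle_t,
\end{equation}
whence \eqref{En2}. Now set
$$
Y_s=\sup_{t\le T}(\vt+t)^s\norm{u(t)}_s^2+\nu\int_0^T(\vt+t)^s\norm u_{s+1}^2dt .
$$
We show by induction that each moment of $Y_s$ is polynomially bounded in $\norm x_{s,\vt}$. For $s=0$, this follows from \eqref{En4} and the exponential martingale inequality.

For $s\ge1$, apply the It\^o formula to $(\vt+t)^s\norm u_s^2$. If $\vt=0$, start from times $t_k\to0$ with $t_k^s\norm{u(t_k)}_s^2\to0$; they exist because $Y_{s-1}<\infty$. By {\bf A3} and the bound $\int_0^T(\vt+t)^s\norm u^{2s+2}dt\le CY_1^sY_0$,
$$
Y_s\le C\Big(\norm x_{s,\vt}^2+Y_{s-1}+(1+Y_0)^C+1_{s\ge2}Y_1^sY_0+\sup_{t\le T}|M^{(s)}_t|\Big),
$$
where $M^{(s)}$ is a martingale with $\langle M^{(s)}\rangle_T\le CY_{s-1}$. The Burkholder inequality completes the induction, and \eqref{En3} follows.
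\end{proof}

\subsection{Coupling on a short time interval}

Fix $N\ge1$ and put $M_N=\nu\mu_{N+1}/4$.

\begin{Proposition}\label{PropStep}
There are integers $\ell\geq6$ and $s$, and numbers $\theta,\tau_0>0$, with the following property. Let $\tau\le\tau_0$, $\delta=\tau^\ell$ and $d=\lceil\tau^{-\theta}\rceil$. Let $\vt\in(0,1]$, $0<h\le\tau\vt$, and let $x,y\in H^\infty$ satisfy
\begin{equation}\label{HypStep}
|x-y|\le\delta,\qquad\norm x_{s,\vt}\le d,\qquad\norm y_{s,\vt}\le d .
\end{equation}
Set $M=M_N$ if $\vt=1$ and $h\ge\tau/2$, and $M=0$ otherwise. Then any two solutions $u=\Psi(x,X)$ and $v=\Psi(y,X')$ can be coupled so that, with probability at least $1-\tau^2$,
\begin{equation}\label{ConclStep}
|u(h)-v(h)|\le|x-y|\exp\Big(c_0\int_0^h\norm u^2-Mh\Big)+\delta^3 .
\end{equation}
\end{Proposition}

\begin{proof}
\emph{Step 1: the parameters and the auxiliary process.}
By {\bf A4}, $e_1,\dots,e_N$ are combinations of finitely many brackets. Let $j$ bound the weights of the corresponding words $i_1\dots i_ki$. We choose
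$$
\ell\ge\max(6j,5/\alpha),\qquad m=8\ell,\qquad s=2m,\qquad\beta=1/(4\ell)\le\alpha .
$$
The constant in $D=Cd^C$ may now depend on these numbers, on $N$ and on the data of the equation. It does not depend on $\theta$, $\tau$, $\vt$, $h$ or the solutions. Only finitely many quantities of type $D$ occur below. We choose $\theta$ so small that all of them are at most $\tau^{-\alpha/8}$ for small $\tau$. The number $\tau_0$ is chosen last.

Let $q=P_N(x-y)$ if $M>0$, and $q=0$ otherwise. The auxiliary process is
$$
\widetilde u=\Psi(y+q,X).
$$
It is driven by the noise of $u$. For $0\leq\eps\leq1$ we have $\norm{y+\eps q}_{s,\vt}\le2d$. With $n$ as in {\bf A2}, let
$$
\Omega_0=\Big\{\sup_{t\le h}\big(\norm{u(t)}_{2,\vt}+\norm{\widetilde u(t)}_{2,\vt}\big)\le\tau^{-1/(4n)}\Big\}.
$$
By \eqref{En3}, $\P(\Omega_0^c)\le D\tau^6\le\tau^5$. On $\Omega_0$ we have $\int_0^h\norm u^2\le\tau^{1/2}$. So, by \eqref{Diff}, $r=\widetilde u-u$ satisfies
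\begin{equation}\label{Close}
|r(t)|\le2|r(0)|\le2\delta,\qquad t\le h.
\end{equation}
We claim that, on $\Omega_0$,
\begin{equation}\label{FP}
|\widetilde u(h)-u(h)|\le|x-y|\exp\Big(c_0\int_0^h\norm u^2-Mh\Big).
\end{equation}
If $M=0$, this is \eqref{Diff}. Otherwise $P_Nr(0)=0$, and {\bf A2} gives $|P_N\partial_tr|\le C\tau^{-1/4}|r|$. Hence $|P_Nr|\le|r(0)|/4$ on $[0,h]$. By \eqref{Diff}, the function $Y(t)=|r(t)|^2\exp(-2c_0\int_0^t\norm u^2)$ then satisfies $Y'\le-4M(Y-Y(0)/16)$. For small $\tau$, this gives
$$
Y(h)\le Y(0)\Big(\frac1{16}+\frac{15}{16}e^{-4Mh}\Big)\le Y(0)e^{-2Mh},
$$
which proves \eqref{FP}. It remains to couple $X$ and $X'$ so that $|\widetilde u(h)-v(h)|\le\delta^3$.

\medskip
\emph{Step 2: Taylor expansion.}
The martingales $h^{-1/2}X(h\,\cdot)$ and $h^{-1/2}X'(h\,\cdot)$ are admissible. Let $S$ and $S'$ be the signatures of their first $d$ coordinates. After this change of time, the vector fields of the equation are $V_0=hF_0$ and $V_i=h^{1/2}F_i$. For words in the letters $0,1,2,\dots$, define
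$$
V_\emptyset(u)=u,\qquad V_{iw}(u)=V_w'(u)V_i(u).
$$
Then $V_w(u)$ is a sum of a bounded number of compositions of the maps $h\nu A$ and $hB_k$, one for each letter $0$. They are evaluated at copies of $u$ and at the vectors $h^{1/2}g_i$, one for each letter $i\ge1$. By {\bf A1}, each of these maps costs two derivatives and gains a factor $C\tau$. Therefore
\begin{equation}\label{Vw}
|V_w(u)|\le C\tau^{[w]/2}(1+\norm u_{s,\vt})^C\prod_{l:\,i_l\ge1}\norm{g_{i_l}}_s,\qquad w=i_1\dots i_k,\quad[w]\le s .
\end{equation}
For $g\in\Tc$, put
$$
\Phi_y(g)=\sum_wg^wV_w(y).
$$
On $\Tc_1$, this map is Lipschitz with constant at most $D\tau^{1/2}\le\tau^{1/4}$.

Iterate the Stratonovich chain rule. This writes $v(ht)$ as $\Phi_y(S'_t)$ plus two sums. The first consists of the terms of weight at most $m$ which contain a letter larger than $d$. The second consists of iterated integrals of the processes $V_{iw}(v(h\,\cdot))$, where $[w]\le m<[iw]$. The martingale parts of these processes involve words of weight at most $m+3\le s$. By \eqref{Strat}, \eqref{En3} and \eqref{Vw}, for $t\le1$,
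\begin{equation}\label{Tay}
\norm{v(ht)-\Phi_y(S'_t)}_{L^{40}(\Omega)}\le D\Big(\sum_{i>d}\norm{g_i}_s+\tau^{(m+1)/2}\Big)\le\delta^4 .
\end{equation}
Here we used $\tau^{(m+1)/2}=\delta^4\tau^{1/2}$, and the fact that the sum is smaller than any power of $\tau$ by {\bf H0}. The same bound holds for $\widetilde u(ht)-\Phi_{y+q}(S_t)$, since we only used admissibility. In particular, $v(ht)-y$ and $\widetilde u(ht)-y$ have $L^{40}$ norms at most $D\tau^{1/2}\le\tau^{3/8}$. Hence
\begin{equation}\label{Exit}
\P\big(|v(ht)-y|>\tau^{1/4}\big)+\P\big(|\widetilde u(ht)-y|>\tau^{1/4}\big)\le2\tau^5 .
\end{equation}

\medskip
\emph{Step 3: moving the translation into the signature.}
If $q=0$, let $Z=0$. Otherwise $h\ge\tau/2$, and $q$ is a combination of brackets of the $V_i$ of weight at most $j$. The sum of the absolute values of the coefficients is at most $C\delta\tau^{-j/2}\le\tau^{5j}$. For small $\tau$, all letters involved are at most $d$. Let $Z$ be the same combination of the $Z_{w,i}$. It has depth $j$ and size $\tau^{5j}$.

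View vector fields as derivations, and brackets as commutators. Substituting $V_i$ for $z_i$ in $Z$ then gives the derivation along $q$. Thus, for every word $w$,
$$
\sum_{w'}Z^{w'}V_{w'w}(u)=V_w'(u)q .
$$
Put $y_\eps=y+(1-\eps)q$ and $g_\eps=e^{\eps Z}g$. In the derivative of $\Phi_{y_\eps}(g_\eps)$, all the terms of weight at most $m$ cancel:
$$
\frac d{d\eps}\Phi_{y_\eps}(g_\eps)=\Phi_{y_\eps}(Zg_\eps)-\sum_wg_\eps^wV_w'(y_\eps)q=-\sum_{[w'w]>m}Z^{w'}g_\eps^wV_{w'w}(y_\eps).
$$
The remaining words have weight at most $m+j\le s$. So \eqref{Vw} gives
$$
|\Phi_y(e^Zg)-\Phi_{y+q}(g)|\le D\tau^{(m+1)/2}|g|.
$$
Together with Step 2, this yields
\begin{equation}\label{Tay2}
\E|\widetilde u(ht)-\Phi_y(e^ZS_t)|\le2\delta^4,\qquad t\le1 .
\end{equation}

\medskip
\emph{Step 4: the coupling.}
Let $a^d$ be the upper left $d\times d$ block of $a$. Let $\pi$ be the projection on the closed ball of radius $\tau^{1/4}$ centred at $0$ in $H$. Set
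$$
\bar a=a^d(y),\qquad b(g)=a^d\big(y+\pi(\Phi_y(g)-y)\big)-\bar a,\qquad g\in\Tc_1 .
$$
By {\bf H1} and the Lipschitz bound on $\Phi_y$, we have $\norm b_{(\beta)}\le3\Lambda\tau^{\alpha/4}$. Moreover,
$$
\Vert a^d(v(ht))-\bar a-b(S'_t)\Vert\le\Lambda|v(ht)-\Phi_y(S'_t)|^\alpha+\Lambda1_{|v(ht)-y|>\tau^{1/4}},
$$
and the same holds with $(\widetilde u,e^ZS)$ in place of $(v,S')$. Finally, by \eqref{Close},
$$
\E\norm{a(u(ht))-a(\widetilde u(ht))}\le\Lambda(2\delta)^\alpha+\Lambda\tau^5 .
$$
Since $\delta^\alpha\le\tau^5$, the bounds \eqref{Tay}, \eqref{Exit} and \eqref{Tay2} show that \eqref{HypSig} holds with $\eta=C\tau^5$, for some $C\geq1$. For small $\tau$, we also have $D_0\norm b_{(\beta)}\log\frac1\eta\le1$.

We apply Proposition \ref{PropSig} and lift the coupling to all the coordinates of $X$ and $X'$. Since $\delta^{4\beta}=\tau$,
$$
\P\big(|e^ZS_1-S'_1|>\delta^4\big)\le D\tau^4\log\tfrac1\tau\le\tau^3 .
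$$
By \eqref{Tay}, \eqref{Tay2} and the Lipschitz bound on $\Phi_y$, we get $|\widetilde u(h)-v(h)|\le\delta^3$ outside an event of probability $\tau^3+C\delta$. With \eqref{FP}, this proves the proposition.
\end{proof}

\subsection{Iteration of the coupling}

\begin{Proposition}\label{PropT}
Let $N\ge1$ and $T>0$. There are $c,\delta_0\in(0,1)$ with the following property. Assume that
$$
\delta\le\delta_0,\qquad|x-y|\le\delta^2,\qquad|x|^2\le\frac\nu{2c_0}\log\frac1\delta .
$$
Then any two solutions $u,v$ starting from $x,y\in H$ can be coupled so that, with probability at least $1-\delta^c$,
$$
|u(T)-v(T)|\le2\delta^2\exp\Big(c_0\int_0^T\norm u^2-M_N(T-1)^+\Big).
$$
\end{Proposition}

\begin{proof}
Define $\tau$ and $d$ from $\delta$ as in Proposition \ref{PropStep}. Choose a grid $\delta^8=t_0<\dots<t_K=T$, geometric on $[t_0,T\wedge1]$ and uniform on $[1,T]$ if $T>1$, such that
$$
\tau\vt_k/2\le t_{k+1}-t_k\le\tau\vt_k,\qquad\vt_k=t_k\wedge1 .
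$$
Then $K\le C\tau^{-1}\log\frac1\tau$.

Let $X$ and $X'$ be the martingales driving $u$ and $v$. We take them independent on $[0,t_0]$. Suppose that they are built on $[0,t_k]$, and consider the conditional law of each given its own past. If $u(t_k)$ and $v(t_k)$ satisfy \eqref{HypStep} with $\vt=\vt_k$, we couple these laws on $[t_k,t_{k+1}]$ by Proposition \ref{PropStep}. Otherwise we couple them independently. By Section \ref{SecCoup}, this defines a coupling of $X$ and $X'$. We discard four events.

(i) At some step, \eqref{HypStep} holds and \eqref{ConclStep} fails. This has probability at most $K\tau^2$.

(ii) For some $k$, $\norm{u(t_k)}_{s,\vt_k}$ or $\norm{v(t_k)}_{s,\vt_k}$ exceeds $d$. By \eqref{En3} with $\vt=0$ and $p$ large, this has probability at most $C(\log\frac1\delta)^Cd^{-p}\le\tau$.

(iii) We have $\exp(c_0\int_0^T\norm u^2)>1/(2\delta)$. By \eqref{En2}, this has probability at most $C\delta^{\gamma_0\nu/(2c_0)}$.

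(iv) We have $|v(t_0)-\Psi(y,X)(t_0)|>\delta^3$. To estimate this event, let $\bar v=\Psi(y,0)$, so that $2\nu\int_0^\infty\norm{\bar v}^2\le|y|^2$. The It\^o formula, {\bf A2} and the Gronwall lemma give
$$
\E|v(t_0)-\bar v(t_0)|^2\le B_0t_0e^{c_0|y|^2/\nu}\le C\delta^7,
$$
and the same holds for $\Psi(y,X)$ in place of $v$. So the probability is at most $C\delta$.

The total probability is at most $\delta^c$ for some $c>0$ and small $\delta$. We may also assume that $(K+1)\delta\le e^{-M_NT}$. Outside the four events, we have by induction
$$
|u(t_k)-v(t_k)|\le e^{c_0\int_0^{t_k}\norm u^2}\big(\delta^2e^{-M_N(t_k-1)^+}+(k+1)\delta^3\big)\le\delta .
$$
Indeed, the case $k=0$ follows from \eqref{Diff} and (iv). At each step, the last inequality and (ii) give \eqref{HypStep}, so that \eqref{ConclStep} holds. Taking $k=K$ ends the proof.
\end{proof}

\subsection{Probability of reaching a small ball}

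\begin{Lemma}\label{LemBall}
Let $R,r_0>0$. For every sufficiently large $T$, there is $p_0>0$ such that $\P(|u(T)|\le r_0)\ge p_0$ for every solution with $|u(0)|\le R$.
\end{Lemma}

\begin{proof}
Let $\eps>0$, $d\geq1$ and $Y=\eps^2-\sum_{i\le d}(X^i)^2$. As long as $Y\ge0$, the drift of $Y^2$ is at least
$$
4\Lambda^{-1}(\eps^2-Y)-2\Lambda d\,Y\ge-3\Lambda^3d^2\eps^{-2}Y^2 .
$$
By optional stopping, $Y$ stays positive on $[0,T]$ with probability at least $\exp(-3\Lambda^3d^2\eps^{-2}T)$. On the other hand,
$$
\P\Big(\sup_{t\le T}|X^i(t)|>i^2\text{ for some }i>d\Big)\le2\sum_{i>d}e^{-i^4/(2\Lambda T)},
$$
which is much smaller when $d$ is large. Hence, by {\bf H0}, the process $\xi=GX$ satisfies $\sup_{t\le T}\norm\xi_2\le C\eps$ with probability at least some $p_0(\eps,T)>0$.

On this event, {\bf A1} gives $|\nu A\xi+B(\xi)|\le C\eps$. Apply {\bf A2} to $\xi$ and $z=u-\xi$. For small $\eps$,
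$$
\frac d{dt}|z|^2\le-\nu\norm z^2+C\eps^2|z|^2+C\eps|z|\le-\frac\nu2|z|^2+C\eps^2 .
$$
Thus $|u(T)|\le e^{-\nu T/4}R+C\eps$, with $C$ independent of $T$.
\end{proof}

\subsection{Conclusion}

Take $x=y$ in Proposition \ref{PropT} and let $\delta\to0$. We find that all solutions starting from $x$ have the same law $\Pc_T(x,\cdot)$ at time $T$. The same proposition shows that this law is weakly continuous in $x$. By stability under conditioning, every solution is Markov with transition function $(\Pc_t)$. This proves uniqueness in law and the Feller property. The energy inequality and the Krylov--Bogolyubov argument give an invariant measure $\mu$ with $\int|u|^2d\mu<\infty$.

We turn to \eqref{Mix}. Let $\kappa=4c_0/\nu$, and choose $N$ such that $2e^{2\kappa B_0-M_N}\le\frac12$. Let $c$ and $\delta_0$ be given by Proposition \ref{PropT} for $T=2$. Put $p=\min(c/2,\gamma_0/\kappa)$, and choose $\rho_0\le\delta_0^2$ such that $2^{-p}+\rho_0^p<1$. Define
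$$
\rho(x,y)=|x-y|\,e^{\kappa(|x|^2\wedge|y|^2)},\qquad\dd=1\wedge(\rho/\rho_0)^p .
$$
Suppose that $0<\dd(x,y)<1$ and $|x|\le|y|$. Then Proposition \ref{PropT} applies with $\delta=|x-y|^{1/2}$. When the coupling succeeds,
$$
\rho(u(2),v(2))\le2\delta^2e^{-M_N}\exp\Big(\kappa|u(2)|^2+\kappa\nu\int_0^2\norm u^2\Big).
$$
It fails with probability at most $\delta^c\le\rho(x,y)^p=\rho_0^p\,\dd(x,y)$. So \eqref{En2} gives
$$
W_\dd(\Pc_2(x,\cdot),\Pc_2(y,\cdot))\le(2^{-p}+\rho_0^p)\,\dd(x,y).
$$
In particular $\Pc_2^*$ does not increase $W_\dd$. So the same inequality holds with $\Pc_T$ in place of $\Pc_2$, for every even $T\geq2$.

Set $V(x,y)=|x|^2+|y|^2$ and $R=2B_0/\nu$. Fix a large even $T$. By \eqref{En1}, every coupling satisfies
$$
\E V(u(T),v(T))\le V(x,y)/8+R/2.
$$
If $V(x,y)\le R$, Lemma \ref{LemBall} and the independent coupling give $\E\,\dd(u(T),v(T))\le1-p_0^2/2$. Hence there is $\eps\in(0,1)$ such that
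$$
W_\dd(\Pc_T(x,\cdot),\Pc_T(y,\cdot))\le(1-\eps)\,\dd(x,y)\qquad\text{if }\dd(x,y)<1\text{ or }V(x,y)\le R .
$$
As in \cite{HMS}, let $\widetilde\dd=(\dd\,(1+\eps V/R))^{1/2}$. By the Schwarz inequality,
$$
W_{\widetilde\dd}(\Pc_T(x,\cdot),\Pc_T(y,\cdot))^2\le W_\dd(\Pc_T(x,\cdot),\Pc_T(y,\cdot))\Big(1+\frac\eps2+\frac{\eps V(x,y)}{8R}\Big).
$$
If $\dd<1$ or $V\le R$, this is at most $(1-\eps)(1+\eps/2)\widetilde\dd^2$. Otherwise it is at most $1+\frac{5\eps V}{8R}\le\frac{1+5\eps/8}{1+\eps}\widetilde\dd^2$. So $\Pc_T^*$ is a strict contraction for $W_{\widetilde\dd}$.

Since $1\wedge|x-y|\le\widetilde\dd\le C(1+V)$, iteration gives \eqref{Mix} for $t\in T\N$, and \eqref{En1} extends it to all $t$. Applied to Dirac masses, \eqref{Mix} shows that $\mu$ is the only invariant probability measure. Theorem \ref{ThCrt} is proved. \qed

\section{The two-dimensional Navier--Stokes equations}

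\subsection{Notations and main results}

Let $H$ be the space of square integrable, divergence free vector fields with zero mean on $\R^2/(2\pi\Z)^2$, and let $\Pi$ be the Leray projection. Put
$$
A=-\Delta,\qquad B(u,v)=\Pi((u\cdot\nabla)v),\qquad B(u)=B(u,u).
$$
Then \eqref{Eq} is the periodic NS system. As in the theorems of \cite{Od}, there is no deterministic force. The only non degeneracy condition on $G$ is the following.

\medskip
\noindent{\bf H2} {\it The linear span of the $g_i$ contains the four vector fields}
$$
k^\perp\cos(k\cdot x),\qquad k^\perp\sin(k\cdot x),\qquad k\in\{(1,0),(1,1)\}.
$$

\begin{Theorem}\label{ThNS}
Let $\nu>0$ and $\alpha\in(0,1]$ be arbitrary, and assume {\bf H0}, {\bf H1} and {\bf H2}. For every initial condition in $H$, the NS equations have a solution, which is unique in law. There is a unique invariant probability measure, and \eqref{Mix} holds.
\end{Theorem}

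The next result shows that the H\"older condition in {\bf H1} is optimal.

\begin{Theorem}\label{ThSharp}
Let $\nu>0$. Let $\omega:(0,\infty)\to(0,\infty)$ be nondecreasing, with $r^{-\alpha}\omega(r)\to\infty$ as $r\to0$ for every $\alpha>0$. There are positive multiples $g_i$ of the $e_i$ satisfying {\bf H0}, and a continuous diagonal $a=\sigma^2$ with
$$
1\le a(u)\le2,\qquad\norm{a(u)-a(v)}_{\Lc(\ell^2)}\le C\omega(|u-v|),
$$
for which NS has two stationary solutions with different laws at time $0$. Moreover, $u\mapsto G\sigma(u)$ is bounded and H\"older continuous of every exponent less than $1$ for the Hilbert--Schmidt norm.
\end{Theorem}

\subsection{Proof of Theorem \ref{ThNS}}

We check the assumptions of Theorem \ref{ThCrt}. Assumption {\bf A0} is classical; see \cite[Chapter 2]{KS}.

The $\ell^1$ norm of the Fourier coefficients of $u$ is at most $C\vt^{-1/2}\norm u_{2,\vt}$. By the Young inequality,
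$$
\vt\norm{B(u,v)}_{s,\vt}\le C\vt^{1/2}\norm{u\otimes v}_{s+1,\vt}\le C\norm u_{s+2,\vt}\norm v_{s+2,\vt},
$$
which is {\bf A1}.

Assumption {\bf A2} follows from the relations
$$
(B(u,v),v)=0,\qquad|(B(r,u),r)|\le C\norm u\,|r|\,\norm r,\qquad|P_NB(u,v)|\le C_N|u||v|.
$$

For $s=1$, {\bf A3} follows from $(B(u),Au)=0$. For $s\ge2$, use the Leibniz rule. The term with $s+1$ derivatives on one factor vanishes by incompressibility. The embedding $H^{1/3}\subset L^3$ and interpolation between $H^1$ and $H^{s+1}$ give
$$
|(B(u),A^su)|\le C\sum_{k=1}^s\norm u_{k+\frac13}\norm u_{s-k+\frac43}\norm u_{s+\frac13}\le C\norm u^{1+\frac1s}\norm u_{s+1}^{2-\frac1s}.
$$
Then {\bf A3} follows from the Young inequality.

The verification of {\bf A4} is the computation of \cite{EM,HM1}. If the constant fields $g$ and $g'$ belong to $\Lc$, then so does
$$
[g,[g',F_0]]=-B(g,g')-B(g',g),
$$
by the Jacobi identity. Let $\psi_k$ be the complex velocity field with vorticity $e^{\ii k\cdot x}$. Then
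$$
B(\psi_k,\psi_l)+B(\psi_l,\psi_k)=\pm(k^\perp\cdot l)(|k|^{-2}-|l|^{-2})\psi_{k+l}.
$$
Let $\mathcal Z$ be the set of $k$ such that $\psi_k$ lies in the complexification of $\Lc$. It is symmetric, and it contains the sum of any two of its elements which are not collinear and have different lengths. By {\bf H2}, it contains $(1,0)$ and $(1,1)$, hence also $(0,1)$. So from any $k\in\mathcal Z$ with $|k|>1$, we can make any unit step which is not collinear with $k$. Starting from $(1,1)$, such steps reach all of $\Z^2\setminus\{0\}$. This proves {\bf A4}. \qed

\subsection{Proof of Theorem \ref{ThSharp}}

The energy in a dyadic shell of modes reveals, with high precision, the intensity of the noise on that shell. We let the intensity on each shell copy one bit from the next shell. The value of this bit is then decided at infinite frequency, somewhat as in Tsirelson's example \cite{Ts}.

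\medskip
\emph{Step 1: construction.}
For $n\ge0$, let $I_n=\{i:4^n\le\mu_i<4^{n+1}\}$, and let $\Pi_n$ be the corresponding projection. The cardinality $\#I_n$ is comparable to $4^n$. Given integers $0=n_2<n_3<\cdots$, put
$$
s_n=k+\tfrac32\quad(n_k\le n<n_{k+1}),\qquad\gamma_n=2^{-(s_1+\dots+s_n)},\qquad\kappa_n=2^{-n/8}.
$$
Set $g_i=\gamma_ne_i$ for $i\in I_n$. Since $s_n\to\infty$, {\bf H0} holds. Define
$$
R_n(u)=\Big(\frac1{\#I_n}\sum_{i\in I_n}\frac{2\nu\mu_i}{\gamma_n^2}(u,e_i)^2\Big)^{1/2},\qquad
\chi_n(u)=1\wedge\Big(\frac{R_{n+1}(u)^2-1}{\kappa_{n+1}}\Big)^+ .
$$
The seminorm $R_n$ satisfies $R_n(u)\le C|\Pi_nu|/\gamma_n$, and $\chi_n$ is a $3/\kappa_{n+1}$-Lipschitz function of $R_{n+1}$. Let $a(u)$ be the diagonal operator whose entries on $I_n$ are
$$
a_n(u)=1+\kappa_n\chi_n(u).
$$

In Step 2 we obtain constants $C_k^*$ which do not depend on the sequence $(n_k)$. For $k\ge3$, we choose $n_k$ so large that
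\begin{equation}\label{Choice}
C_k^*\le2^{n/4}\quad\text{and}\quad\omega(2^{-(2k+3)n})\ge\kappa_n\qquad\text{for all }n\ge n_k .
\end{equation}
Since $\gamma_n^2\ge2^{-2ns_n}$, it follows that $\kappa_n\le C\omega(\gamma_{n+1}^2)$ for all $n$. With $r=|u-v|$, we have
$$
|a_n(u)-a_n(v)|\le\min(\kappa_n,Cr/\gamma_{n+1}).
$$
If $r\ge\gamma_{n+1}^2$, the first term is at most $C\omega(r)$. Otherwise the second is at most $Cr^{1/2}\le C\omega(r)$. So $a$ has the required modulus, and it is continuous because $\kappa_n\to0$. For $\alpha<1$, the same bound gives
$$
\norm{G\sigma(u)-G\sigma(v)}_{\rm HS}\le Cr^\alpha\sum_n2^n\gamma_n\gamma_{n+1}^{-\alpha}.
$$
The series converges, because $s_n\le n+4$ and $\gamma_n$ decays faster than any exponential.

\medskip
\emph{Step 2: the nonlinearity is negligible on high shells.}
Fix $b\in\{0,1\}$ and $K\ge1$. Let $a^{K,b}$ be obtained from $a$ by replacing $\chi_n$ with the constant $b$ for all $n\ge K$. This coefficient is Lipschitz. By Theorem \ref{ThNS}, the corresponding equation has a stationary solution $u=\Psi(u(0),X)$.

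We have $\gamma_n\le2^{-7n/2}$, so $\sum_i\norm{g_i}^2$ is bounded by an absolute constant. Since $(B(u),u)=(B(u),Au)=0$, the usual energy and enstrophy estimates give
$$
\E\norm u^p\le C_p\quad(p\geq1),\qquad\E\norm u_2^2\le C,
$$
with constants independent of $K$, $b$ and $(n_k)$. By \eqref{En3}, all Sobolev norms of $u$ have finite moments.

Fix $n$, write $s_n=k+\frac32$, and put $\Gamma_n=2^{ns_n}\gamma_n\ge1$. The sequence $(s_l)$ is nondecreasing, so $\gamma_l\le\Gamma_n2^{-ls_n}$ for every $l$. Hence
$$
\sum_i\norm{g_i}_k^2\le C_k\sum_l4^{(k+1)l}\gamma_l^2\le C_k\Gamma_n^2 .
$$
The It\^o formula for $\norm u_k^2$, stationarity and {\bf A3} give $\E\norm u_{k+1}^2\le C_k\Gamma_n^2$. Since $\norm{B(u)}_k\le C_k\norm u_2\norm u_{k+1}$, we get
$$
\E|\Pi_nB(u)|\le C_k\Gamma_n2^{-nk}.
$$
Let $z(t)=\int_0^te^{-\nu A(t-r)}G\,dX(r)$. The Duhamel formula now gives
\begin{equation}\label{Negl}
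\limsup_{t\to\infty}\E R_n(u(t)-z(t))\le C_k^*\gamma_n^{-1}\Gamma_n2^{-n(k+2)}=C_k^*2^{-n/2}.
\end{equation}
This defines $C_k^*$. By \eqref{Choice}, the right-hand side is at most $C2^{-n/4}$ for all $n$.

\medskip
\emph{Step 3: propagation of the bit.}
Put $\eps_n=\E|\chi_n(u(0))-b|$ for $n<K$, and $\eps_K=0$. For $i\in I_n$, let $y_i=\sqrt{2\nu\mu_i}\,(z,e_i)/\gamma_n$. By the It\^o formula,
\begin{align*}
y_i(t)^2={}&\int_0^t2\nu\mu_ie^{-2\nu\mu_i(t-r)}a_n^{K,b}(u(r))\,dr\\
&+2\sqrt{2\nu\mu_i}\int_0^te^{-2\nu\mu_i(t-r)}y_i(r)\,dX^i(r).
\end{align*}
The stochastic terms have variance at most $8$. They are orthogonal for different $i$, because the covariance is diagonal. Averaging over $I_n$ and using stationarity, we obtain for $n\le K$
$$
\limsup_{t\to\infty}\E\big|R_n(z(t))^2-1-\kappa_nb\big|\le\kappa_n\eps_n+C2^{-n}.
$$
Combine this bound and \eqref{Negl}, both at level $n+1$, with the definition of $\chi_n$. We find
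$$
\eps_n\le\eps_{n+1}+C2^{-n/4}/\kappa_{n+1}\le\eps_{n+1}+C2^{-n/8},\qquad n<K .
$$
So there is $n_*$, independent of $K$ and $b$, such that $\eps_{n_*}\le1/4$ whenever $K>n_*$.

Let $K\to\infty$. The laws of $(u(0),X)$ are tight in $H\times C([0,\infty);E)$, and $a^{K,b}\to a$ uniformly. By continuity of $a$ and $\Psi$, any limit point gives a stationary solution $u^b$ for the covariance $a$. Since $\chi_{n_*}$ is bounded and continuous,
$$
\E\chi_{n_*}(u^0(0))\le\tfrac14,\qquad\E\chi_{n_*}(u^1(0))\ge\tfrac34 .
$$
This proves Theorem \ref{ThSharp}. \qed

\begin{Remark}
In this example, $G\sigma(u)$ has a right inverse on $P_NH$ which is bounded uniformly in $u$, for every $N$. So the range condition of \cite{Od} holds for every $N$. The example uses infinitely many modes. We do not know the optimal modulus of continuity when exactly the four modes of {\bf H2} are forced.
\end{Remark}

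\section{The Complex Ginzburg--Landau equation}

\subsection{Notations and main result}

Let $H=L^2((0,\pi);\C)$, viewed as a real Hilbert space, and let $A=-\partial_x^2$ with Dirichlet boundary conditions. For $\nu,\eta>0$ and $\lambda\in\R$, we consider
\begin{equation}\label{CGL}
du+(\nu+\ii)Au\,dt+(\eta+\ii\lambda)|u|^2u\,dt=G\sigma(u)\,dW,
\end{equation}
where the modulus in the cubic term is taken pointwise.

\begin{Theorem}\label{ThCGL}
Assume {\bf H0} and {\bf H1}, with any $\alpha\in(0,1]$. Assume that the real span of the $g_i$ contains $\sin x$, $\ii\sin x$, $\sin2x$ and $\ii\sin2x$. Then all the conclusions of Theorem \ref{ThCrt} hold for \eqref{CGL}.
\end{Theorem}

\subsection{Proof of Theorem \ref{ThCGL}}

We take $B(u)=\ii Au+(\eta+\ii\lambda)u^2\bar u$. The space $H^s$ is the Sobolev space of odd $2\pi$-periodic functions, so $B$ preserves $H^\infty$. The equation is parabolic and $L^2$-subcritical, and {\bf A0} is classical. Assumption {\bf A1} is obtained as for NS, since the $\ell^1$ norm of the Fourier coefficients is now at most $C\vt^{-1/4}\norm u_{1,\vt}$.

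The term $\ii Au$ commutes with $P_N$ and does not contribute to the scalar products in {\bf A2} and {\bf A3}. For complex numbers $u$ and $r$,
\begin{align*}
\mathrm{Re}\big((\eta+\ii\lambda)(|u+r|^2(u+r)-|u|^2u)\bar r\big)&\ge\eta|r|^4-C|u||r|^3-C|u|^2|r|^2\\
&\ge-C|u|^2|r|^2 .
\end{align*}
Together with $\eta>0$ and $\norm u_{L^\infty}^2\le C|u|\norm u$, this gives {\bf A2}.

The product estimate in $H^s$ and interpolation give
$$
|(B(u),A^su)|\le C\norm u_{L^\infty}^2\norm u_s^2\le C|u|^{4-p}\norm u_{s+1}^{p},\qquad p=\frac{2s+1}{s+1}<2,
$$
whence {\bf A3}.

Finally, suppose that $\Lc$ contains $\C\sin kx$. Take the brackets of $F_0$ with $\sin x$, $\sin x$ and $c\sin kx$, where $c\in\C$. This shows that $\Lc$ contains $(\eta+\ii\lambda)(2c+\bar c)\sin^2x\,\sin kx$, hence all complex multiples of
$$
4\sin^2x\,\sin kx=2\sin kx-\sin(k+2)x-\sin(k-2)x .
$$
Starting from $k=1$ and $k=2$, we obtain {\bf A4} by induction. Theorem \ref{ThCrt} applies. \qed

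\end{document}
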